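\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Hp}{{\mathbb H}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}

\begin{document}

\title[The Dimension of the Spectrum of the Fibonacci Hamiltonian]{Monotonicity and Sharp Asymptotics of the Fractal Dimension of the Spectrum of the Fibonacci Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the fractal dimension of the spectrum of the Fibonacci Hamiltonian has negative derivative at every value of the coupling constant $\lambda>0$. The dimension equals $1-2\lambda/\pi^2+o(\lambda)$ as $\lambda\to0$, and we determine it to all orders in $1/\log\lambda$ as $\lambda\to\infty$. The dimension of the density of states measure, its H\"older exponent, and the upper transport exponent are strictly decreasing as well. For every irrational frequency, the Hausdorff dimension of the spectrum of the Sturmian Hamiltonian is non-increasing in $\lambda$.
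\end{abstract}

\maketitle

\section{Introduction}

A Sturmian Hamiltonian is an operator in $\ell^2(\Z)$ of the form
\begin{equation}\label{oper}
[Hu](n)=u(n+1)+u(n-1)+\lambda\chi_{[1-\alpha,1)}(n\alpha+\theta \bmod 1)\,u(n),
\end{equation}
with coupling constant $\lambda>0$, irrational frequency $\alpha\in(0,1)$, and phase $\theta$. The choice $\alpha=\phi^{-1}$, where $\phi=(\sqrt5+1)/2$, gives the Fibonacci Hamiltonian, the standard model of a one-dimensional quasicrystal. The spectrum $\Sigma_{\alpha,\lambda}$ does not depend on $\theta$, and it is a Cantor set of zero Lebesgue measure \cite{su2,bist}. We write $\nu_{\alpha,\lambda}$ for the density of states measure and $N_{\alpha,\lambda}$ for its distribution function. In the Fibonacci case we drop $\alpha$ from the notation.

Damanik, Gorodetski, and Yessen \cite{DGY}, building on \cite{Cas,DG09,Can}, proved that the Hausdorff and box counting dimensions of $\Sigma_\lambda$ agree for every $\lambda>0$. Denote their common value by $D(\lambda)$. Its dependence on $\lambda$ has been studied at the two ends of the range. Damanik, Embree, Gorodetski, and Tcheremchantsev \cite{DEGT} showed that for large $\lambda$,
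\begin{equation}\label{degt}
\frac{f^*}{\log(2\lambda+22)}\le D(\lambda)\le\frac{f^*}{\log(\lambda-O(1))},\qquad f^*=\log(1+\sqrt2),
\end{equation}
and Damanik and Gorodetski \cite{DG11} found $C_1,C_2>0$ such that for small $\lambda$,
\begin{equation}\label{dg}
1-C_1\lambda\le D(\lambda)\le1-C_2\lambda.
\end{equation}
Two questions left open by this work are whether $D$ is monotone and whether it has a right derivative at zero; see \cite[Section~8]{DEG}, where the second is Problem~8.3. The purpose of this paper is to answer both, and to close the gap in \eqref{degt}.

\begin{theorem}\label{thmmono}
We have $D'(\lambda)<0$ for every $\lambda>0$. The function $D$ is a real analytic diffeomorphism of $(0,\infty)$ onto $(0,1)$.
\end{theorem}

The analyticity was known \cite{Can,DGY,Pol}; the sign of the derivative is the new assertion. For $\lambda>1$, let $s(\lambda)$ be the unique positive solution of
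\begin{equation}\label{sdef}
\sinh(s\log\lambda)=2^{-s}.
\end{equation}

\begin{theorem}\label{thmasym}
{\rm (a)} As $\lambda\to0$,
$$
D(\lambda)=1-\frac{2}{\pi^2}\,\lambda+O\Big(\frac{\lambda}{\log(1/\lambda)}\Big).
$$
{\rm (b)} There is a constant $C$ such that for all sufficiently large $\lambda$,
$$
s(\lambda+C)\le D(\lambda)\le s(\lambda-C).
$$
\end{theorem}

Apply the implicit function theorem to $s\log\lambda=\operatorname{arcsinh}2^{-s}$. It shows that $s(\lambda)$ is a convergent power series in $1/\log\lambda$ for large $\lambda$, and we obtain the following.

\begin{coro}
As $\lambda\to\infty$, $D(\lambda)=s(\lambda)+O(\lambda^{-1}(\log\lambda)^{-2})$. In particular,
$$
\lim_{\lambda\to\infty}\Big(\frac{f^*}{D(\lambda)}-\log\lambda\Big)=\frac{\log2}{\sqrt2}.
$$
\end{coro}

For comparison, \eqref{degt} confines the limit points of this expression to $[0,\log 2]$. Both parts of Theorem~\ref{thmasym} have non-rigorous precursors. Gap widths and dimensions at small coupling were computed to first order by Sire and Mosseri \cite{SM} and by R\"udinger and Sire \cite{RS}, and part (a) confirms what such perturbation theory suggests. Equation \eqref{sdef} is the one produced by the approximate renormalization scheme of Niu and Nori \cite{NN}; compare \cite{PBJ}.

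Three further exponents are studied in \cite{DGY}: the dimension of $\nu_\lambda$, the optimal H\"older exponent $\gamma_\lambda$ of $N_\lambda$, and the time-averaged upper transport exponents $\alpha_u^+=\alpha_u^-$, which measure the speed of the fastest part of a wavepacket. Monotonicity of the first was conjectured by Damanik, Gorodetski, and Solomyak \cite[Section~5]{DGS}.

\begin{theorem}\label{thmother}
We have $\frac{d}{d\lambda}\dim_H\nu_\lambda<0$ for every $\lambda>0$. The exponents $\gamma_\lambda$ and $\alpha_u^\pm(\lambda)$ are strictly decreasing on $(0,\infty)$.
\end{theorem}

Theorems~\ref{thmmono} and \ref{thmother} will be derived from a result that holds for all frequencies.

\begin{theorem}\label{thmall}
For every irrational $\alpha\in(0,1)$ and every Borel set $Y\subset[0,1]$, the function
$$
\lambda\mapsto\dim_H\{E\in\Sigma_{\alpha,\lambda}:N_{\alpha,\lambda}(E)\in Y\}
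$$
is non-increasing on $(0,\infty)$. In particular, $\dim_H\Sigma_{\alpha,\lambda}$ is non-increasing in $\lambda$.
\end{theorem}

Strict monotonicity is false in this generality. If the continued fraction coefficients of $\alpha$ satisfy $(a_1\cdots a_n)^{1/n}\to\infty$, then $\dim_H\Sigma_{\alpha,\lambda}=1$ for $\lambda\ge24$ by Liu, Qu, and Wen \cite{LQW}. Theorem~\ref{thmall} extends this identity to all $\lambda>0$. We do not decide whether strict monotonicity holds for all the remaining frequencies.

The main new ingredient is Proposition~\ref{propheight} in Section~\ref{gapsec}: in each gap of each periodic approximant, the maximum of the Lyapunov exponent increases with $\lambda$. We prove it by means of a second difference equation satisfied by the Floquet solutions. These maxima are the heights of the slits in the comb domain of Marchenko and Ostrovskii \cite{MO,EY}, so the combs are nested. The passage from nested domains to dimensions, in Section~\ref{monosec}, is an instance of Hamilton's theorem \cite{Ham} on the distortion of boundary sets by conformal maps; we give a direct proof adapted to our setting. Sections~\ref{smallsec} and \ref{largesec} establish the two parts of Theorem~\ref{thmasym}. The appendix uses the hyperbolicity of the trace map to deduce Theorems~\ref{thmmono} and \ref{thmother}.

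\section{The Gaps of the Approximating Periodic Spectra}\label{gapsec}

Let $p/q\in(0,1)$ be in lowest terms, put $v(n)=\chi_{[1-p/q,1)}(np/q\bmod1)$, and consider
\begin{equation}\label{eve}
u(n+1)+u(n-1)+\lambda v(n)u(n)=Eu(n).
\end{equation}
We use standard Floquet theory; see \cite{Te}. The trace $\Delta(E,\lambda)$ of the transfer matrix over a period is a monic polynomial in $E$ of degree $q$ with simple real zeros. Its critical points $E_1<\dots<E_{q-1}$ are simple and obey $|\Delta(E_m)|\ge2$, with equality only if the transfer matrix is $\pm I$. For real $E$ with $|\Delta|\ge2$, define the Lyapunov exponent $h=h(E,\lambda)\ge0$ by $|\Delta|=2\cosh(qh)$, and put
$$
h_m(\lambda)=h(E_m(\lambda),\lambda).
$$

Let $u_1,u_2$ be linearly independent real solutions of \eqref{eve} and $y=(u_1,u_2)^T$. Then $y(n+q)=Wy(n)$ for a matrix $W\in SL(2,\R)$ with trace $\Delta$. Choose $r\in\{1,\dots,q-1\}$ with $rp\equiv-1\pmod q$. The next lemma is a form of the Fricke--Vogt invariant.

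\begin{lemma}\label{lemcomm}
There is $A\in SL(2,\R)$ such that $y(n+r)=Ay(n)$ for $0\le n\le q-1$. It satisfies $\tr(W^{-1}A^{-1}WA)=2+\lambda^2$. In particular, $h_m(\lambda)>0$ for $\lambda>0$.
\end{lemma}

\begin{proof}
Replacing $n$ by $n+r$ lowers the residue of $np$ by one. Hence $v(n+r)-v(n)$ equals $1$ for $n\equiv0$, equals $-1$ for $n\equiv-1$, and vanishes otherwise. Define $A$ by $Ay(0)=y(r)$ and $Ay(1)=y(r+1)$. It has determinant one by constancy of the Wronskian. Equation \eqref{eve} at the sites $1,\dots,q-2$ gives the first claim, and at the sites $0$ and $q-1$ it gives
$$
y(r-1)=A[y(-1)-\lambda y(0)],\qquad y(q+r)=A[y(q)+\lambda y(q-1)].
$$
We also have $Wy(r-1)=y(q+r-1)=AWy(-1)$ and $y(q+r)=WAy(0)$. Thus $G=W^{-1}A^{-1}WA$ obeys
$$
G[y(-1)-\lambda y(0)]=y(-1),\qquad Gy(0)=y(0)+\lambda y(-1).
$$
Computing in the basis $y(-1),y(0)$, we get $\tr G=2+\lambda^2$. This excludes $W=\pm I$.
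\end{proof}

Suppose now that $|\Delta|>2$, and take Floquet solutions $u_1(n)=e^{hn}\xi(n)$ and $u_2(n)=e^{-hn}\eta(n)$. The vector $\zeta=(\xi,\eta)^T$ satisfies $\zeta(n+q)=\pm\zeta(n)$, and $W=\pm\Lambda^q$ with $\Lambda=\operatorname{diag}(e^h,e^{-h})$. The trace in Lemma~\ref{lemcomm} equals $2-4A_{12}A_{21}\sinh^2(qh)$, so that
$$
A_{12}A_{21}=-\rho^2,\qquad \rho=\frac{\lambda}{2\sinh(qh)}.
$$
Put $M_n=\Lambda^{-n-r}A\Lambda^n$ for $0\le n\le q-1$ and extend $M_n$ periodically in $n$. After multiplying $u_2$ by a suitable non-zero constant, we obtain the \emph{dual equation}
\begin{equation}\label{dual}
\zeta(n+r)=M_n\zeta(n),\qquad M_n=\begin{pmatrix}a&-b_n\\c_n&d\end{pmatrix},\qquad n\in\Z,
\end{equation}
where
\begin{equation}\label{entries}
ad=1-\rho^2,\qquad b_n=\rho e^{-h(2n-q+1)},\qquad c_n=\rho e^{h(2n-q+1)}\qquad(0\le n\le q-1).
\end{equation}
Locally, all these objects can be chosen to depend smoothly on $(E,\lambda)$.

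We write $\langle f\rangle$ for the sum of a $q$-periodic sequence over a period, and $f_+(n)=f(n+r)$. Quadratic expressions in $\zeta$ are $q$-periodic. Set
$$
P=\langle b\eta^2\rangle>0,\qquad Q=\langle c\xi^2\rangle>0.
$$

\begin{lemma}\label{lemcrit}
At $E=E_m$ we have
$$
\langle\xi\eta\rangle=0,\qquad aQ=dP,\qquad |a-d|\le2\rho(\cosh(qh)-1)\le\lambda.
$$
\end{lemma}

\begin{proof}
Differentiate \eqref{eve} for $u_1$ with respect to $E$, multiply by $u_2$, and sum over a period. This shows that $\langle\xi\eta\rangle=\langle u_1u_2\rangle$ is $q\,\partial_Eh$ times the Wronskian, which gives the first claim. The second follows from
$$
0=\langle\xi_+\eta_+\rangle=aQ-dP+(ad-\rho^2)\langle\xi\eta\rangle.
$$
For the third, evaluate $\langle\xi\xi_+\rangle$ and $\langle\eta\eta_+\rangle$ in two ways: with \eqref{dual}, and with its inverse $\xi=d\xi_++b\eta_+$, $\eta=-c\xi_++a\eta_+$. The result is
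$$
(a-d)\langle\xi^2\rangle=\langle b(\xi\eta+\xi_+\eta_+)\rangle,\qquad
(a-d)\langle\eta^2\rangle=\langle c(\xi\eta+\xi_+\eta_+)\rangle.
$$
Adding these and using the first claim, we find
$$
(a-d)\langle|\zeta|^2\rangle=\langle(b+c-2\rho)(\xi\eta+\xi_+\eta_+)\rangle.
$$
It remains to note that $0\le b+c-2\rho\le2\rho(\cosh(qh)-1)=\lambda\tanh(qh/2)$ and $|\xi\eta|\le|\zeta|^2/2$.
\end{proof}

\begin{prop}\label{propheight}
For all $p/q$, $1\le m\le q-1$, and $\lambda>0$, we have $h_m'(\lambda)>0$.
\end{prop}

\begin{proof}
We have $h_m>0$, and $h_m(\lambda)\to0$ as $\lambda\to0$ because the free operator has no open gaps. It therefore suffices to show that $h_m'$ never vanishes. Denote $\partial_\lambda$ at fixed $E$ by a dot. Since $\partial_Eh=0$ at $E_m$, we have $h_m'=\dot h$ there.

Suppose that $\dot h=0$ at $(E_m,\lambda)$. Then $\dot\rho=\rho/\lambda$, $\dot b=b/\lambda$, and $\dot c=c/\lambda$. Differentiating \eqref{dual} and using $\det M_n=1$, we get
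$$
\det(\zeta_+,\dot\zeta_+)=\det(\zeta,\dot\zeta)+\det(\zeta_+,\dot M\zeta).
$$
Summation over a period gives
$$
0=\big\langle\xi_+(\dot c\xi+\dot d\eta)-\eta_+(\dot a\xi-\dot b\eta)\big\rangle.
$$
Since $\langle\xi\eta\rangle=0$, the dual equation yields
$$
\langle c\xi_+\xi\rangle=aQ,\qquad\langle\xi_+\eta\rangle=-P,\qquad\langle\eta_+\xi\rangle=Q,\qquad\langle b\eta_+\eta\rangle=dP.
$$
Hence $(aQ+dP)/\lambda=\dot aQ+\dot dP$. Multiply this by the number $a/P=d/Q$ to obtain
$$
\frac{2ad}{\lambda}=\dot ad+a\dot d=\partial_\lambda(1-\rho^2)=-\frac{2\rho^2}{\lambda}.
$$
Thus $ad=-\rho^2$, which contradicts \eqref{entries}.
\end{proof}

\section{Monotonicity of the Hausdorff Dimension of the Spectrum}\label{monosec}

In this section we prove Theorem~\ref{thmall}. The frequency $\alpha$ is arbitrary but fixed, and we suppress it. For rational $\alpha$, $\nu_\lambda$ is the density of states measure of \eqref{eve}. On the upper half-plane $\Hp$, define
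\begin{equation}\label{theta}
\Theta_\lambda(z)=\pi+i\int\log(z-E)\,d\nu_\lambda(E).
\end{equation}
By the Thouless formula, $\im\Theta_\lambda$ is the Lyapunov exponent. It is continuous and positive off the spectrum, and $\im\Theta_\lambda(z)\ge\log(|z|-2-\lambda)$ for $|z|>2+\lambda$. Since $\nu_\lambda$ has no atoms, $\re\Theta_\lambda$ extends continuously to $\R$, with boundary values $\pi N_\lambda$. For $\alpha=p/q$ we have $\Delta=2\cos(q(\pi-\Theta_\lambda))$.

Fix $0<s<1$ and consider the kernel
$$
\K(z,w)=\Big(\frac{i}{z-\bar w}\Big)^s=\frac1{\Gamma(s)}\int_0^\infty\tau^{s-1}e^{i\tau z}\,\overline{e^{i\tau w}}\,d\tau,\qquad z,w\in\Hp.
$$
The integral formula shows that $\K$ is positive semidefinite.

\begin{lemma}\label{lemflow}
For every $\alpha\in(0,1)$ and $0<\lambda<\lambda'$, there is a holomorphic map $g:\Hp\to\Hp$ such that $\Theta_\lambda\circ g=\Theta_{\lambda'}$ and
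\begin{equation}\label{energy}
\iint\K(g(z),g(w))\,d\mu(z)\,d\mu(w)\le\iint\K(z,w)\,d\mu(z)\,d\mu(w)
\end{equation}
for every probability measure $\mu$ with compact support in $\Hp$.
\end{lemma}

\begin{proof}
First let $\alpha=p/q$. Partial fractions give
$$
-\frac{\partial_\lambda\Delta(z,t)}{\partial_E\Delta(z,t)}=\frac pq+\sum_{m=1}^{q-1}\frac{\kappa_m(t)}{z-E_m(t)},\qquad
\kappa_m=-\frac{\partial_\lambda\Delta(E_m,t)}{\partial_E^2\Delta(E_m,t)}.
$$
At $E_m$, the sign of $\partial_E^2\Delta$ is opposite to that of $\Delta$. By Proposition~\ref{propheight}, the sign of $\partial_\lambda\Delta$ agrees with that of $\Delta$. Hence $\kappa_m>0$. Solve the L\"owner equation
$$
\frac{dz_t}{dt}=\frac pq+\sum_m\frac{\kappa_m(t)}{z_t-E_m(t)},\qquad z_{\lambda'}=z,
$$
backwards from $t=\lambda'$. The imaginary part grows as $t$ decreases, so the solution exists on $[\lambda,\lambda']$. Put $g(z)=z_\lambda$. By construction $\Delta(z_t,t)$ is constant, and hence so is the continuous function $\Theta_t(z_t)$. For two solutions,
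$$
\frac d{dt}\K(z_t,w_t)=s\sum_m\kappa_m\frac{\K(z_t,w_t)}{(z_t-E_m)\overline{(w_t-E_m)}}.
$$
The right-hand side is a positive semidefinite kernel, and \eqref{energy} follows by integration.

For irrational $\alpha$, take rationals converging to $\alpha$. The frequencies of finite words in the potentials converge. Therefore the density of states measures converge weakly, and the functions \eqref{theta} converge locally uniformly. The corresponding maps $g$ satisfy $\im g(z)\ge\im z$, and they are locally uniformly bounded by the lower bound for $\im\Theta_\lambda$. Any subsequential limit has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmall}]
Write $X_\lambda=\Sigma_\lambda\cap N_\lambda^{-1}(Y)$. Let $\lambda<\lambda'$ and let $g$ be as in Lemma~\ref{lemflow}.

The Lyapunov exponent vanishes on the spectrum \cite{bist}. Thus, for $x\in\Sigma_{\lambda'}$,
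$$
\Theta_\lambda(g(x+i\e))=\Theta_{\lambda'}(x+i\e)\to\pi N_{\lambda'}(x)\qquad\text{as }\e\downarrow0.
$$
It follows that $g(x+i\e)$ stays bounded, and that each of its limit points $x_0$ lies in $\Sigma_\lambda$ and obeys $N_\lambda(x_0)=N_{\lambda'}(x)$. The spectrum is the support of the density of states measure, so these conditions determine $x_0$ for all but countably many $x$. Outside this countable set, $g(x)=\lim_{\e\downarrow0}g(x+i\e)$ exists, and $g$ maps $X_{\lambda'}$ into $X_\lambda$.

Let $0<s<\dim_HX_{\lambda'}$. By Frostman's lemma, $X_{\lambda'}$ carries a probability measure $\mu$ of finite $s$-energy; in particular, $\mu$ has no atoms. Apply \eqref{energy} to the translate of $\mu$ by $i\e$. Since
$$
\cos(\pi s/2)\,|z-\bar w|^{-s}\le\re\K(z,w)\le|z-\bar w|^{-s},
$$
Fatou's lemma gives
$$
\cos(\pi s/2)\iint\frac{d\mu(x)\,d\mu(x')}{|g(x)-g(x')|^s}\le\iint\frac{d\mu(x)\,d\mu(x')}{|x-x'|^s}<\infty.
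$$
So $X_\lambda$ carries the measure $g_*\mu$ of finite $s$-energy, and $\dim_HX_\lambda\ge s$.
\end{proof}

\section{The Dimension of the Spectrum at Small Coupling}\label{smallsec}

We return to the Fibonacci case. Let $F_0=F_1=1$ and $F_{k+1}=F_k+F_{k-1}$. For $k\ge2$, let $\sigma_k$ be the spectrum associated with \eqref{eve} for $p/q=F_{k-1}/F_k$. It consists of $F_k$ bands, and S\"ut\H{o} \cite{su} showed that
\begin{equation}\label{cover}
\Sigma_\lambda\subset\sigma_k\cup\sigma_{k+1}.
\end{equation}
We will find first the heights $h_m$, and then the Lebesgue measure $|\sigma_k|$. Throughout this section $\lambda$ is sufficiently small, and all implied constants are absolute.

The \emph{label} of the $m$-th gap is the integer $j$ with $jp\equiv m\pmod q$ and $-q/2<j\le q/2$. We write
$$
h_{[j]}=h_m,\qquad t_j=\pi m/q.
$$
We need three standard arithmetic facts. First, $p^2\equiv\pm1\pmod q$, so that $r\equiv\pm p$. Second, $\operatorname{dist}(jp/q,\Z)\gtrsim1/|j|$ for $0<|j|<q$. Third, the Denjoy--Koksma inequality \cite{Her} states that for $f$ of bounded variation on $\R/\Z$ and any Fibonacci number $F\le q$,
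\begin{equation}\label{dk}
\Big|\sum_{i=0}^{F-1}f(x\pm ip/q)-F\int f\Big|\lesssim\Var f.
\end{equation}

\begin{prop}\label{propsmall}
Uniformly in $k$ and $j$,
$$
h_{[j]}=\frac{\lambda}{2q\sin(\pi|j|/q)}\big(1+O(\lambda^{1/4})\big).
$$
\end{prop}

\begin{proof}
Consider the dual equation at $E=E_m$, and put $\ell=qh$. By \eqref{entries}, both $b_n$ and $c_n$ have mean value
$$
\omega=\frac{\lambda}{2q\sinh h}\ge\rho.
$$
It suffices to show that
\begin{equation}\label{goal}
\sin(\pi|j|/q)=\omega\big(1+O(\lambda^{1/4})\big),
\end{equation}
since this also gives $\sinh h=O(\lambda)$. We do so by computing a rotation number in two ways.

\emph{Step 1.} Regard $n\in[0,q-1]$ in \eqref{entries} as a real variable. Lift the action of $M_n$ on the space of lines $\R/\pi\Z$ to maps $\tilde M_n$ of $\R$ that depend continuously on $n$. With $\vartheta(n)$ an argument of $\zeta(n)$, put
$$
\Gamma=\frac1q\sum_{n=0}^{q-1}\big(\tilde M_n(\vartheta(n))-\vartheta(n)\big).
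$$
Modulo $\pi$, this does not depend on the choices made. We claim that
\begin{equation}\label{rot}
|\sin\Gamma|=\sin(\pi|j|/q).
\end{equation}

Since the Wronskian is constant, we can choose arguments of the vectors $y(n)$ whose successive differences all lie in $(0,\pi)$ or all lie in $(-\pi,0)$. Lifts of matrices in $SL(2,\R)$ preserve this property. Hence a single lift $\tilde A$ takes the argument of $y(n)$ to that of $y(n+r)$ for all $0\le n\le q-1$. Lift the powers of $\Lambda$ so that they fix $\frac\pi2\Z$. This determines arguments $\vartheta(n)$ of $\zeta(n)=\Lambda^{-n}y(n)$, and continuous lifts $\tilde M_n$ with $\tilde M_n(\vartheta(n))=\vartheta(n+r)$.

By oscillation theory, $u_1$ has $q-m$ nodes per period, so $\vartheta(n+q)=\vartheta(n)\pm\pi(q-m)$. Therefore $\Gamma=\pm\pi(q-m)r/q$. As $mr\equiv-j\pmod q$, \eqref{rot} follows.

By Lemma~\ref{lemcrit}, $a$ and $d$ have the same sign. Changing the signs of both $\eta$ and $M_n$ if necessary, we may assume that $a,d\ge0$. This may introduce a sign in \eqref{dual}, but it affects neither \eqref{rot} nor the quadratic expressions used below. In particular, $\rho\le1$ and $\sqrt{1-\rho^2}$ lies between $a$ and $d$.

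\emph{Step 2: the case $\ell\le\sqrt\lambda$.} Here $b_n$, $c_n$, and $\omega$ all equal $\rho(1+O(\sqrt\lambda))$, and $a-d=O(\rho\lambda)$ by Lemma~\ref{lemcrit}. Thus $M_n$ differs by $O(\rho\sqrt\lambda)$ from the rotation through the angle $\arcsin\rho$. We get $\Gamma=\arcsin\rho+O(\rho\sqrt\lambda)$, and \eqref{goal} follows from \eqref{rot}.

\emph{Step 3: the case $\ell>\sqrt\lambda$.} Here
$$
b_n,c_n\le\rho e^\ell=\frac{\lambda}{1-e^{-2\ell}}=O(\sqrt\lambda).
$$
Put $\tau=(a-d)/2=O(\lambda)$ and $\e=\omega+|\tau|=O(\sqrt\lambda)$. Since $(a+d)/2=\sqrt{1-\rho^2+\tau^2}$, we have
$$
M_n=I+\begin{pmatrix}\tau&-b_n\\c_n&-\tau\end{pmatrix}+O(\e^2).
$$
Choose $J\asymp\lambda^{1/4}/\e$ to be either a Fibonacci number not exceeding $q$ or a multiple of $q$. As step functions of $n/q$, both $b$ and $c$ have variation $O(\sqrt\lambda)$. By \eqref{dk}, their sums over $n,n+r,\dots,n+(J-1)r$ equal $J\omega+O(\sqrt\lambda)$. The norms of the corresponding matrices $M-I$ therefore add up to $O(\lambda^{1/4})$. Hence all partial products are close to $I$, and
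\begin{equation}\label{block}
M_{n+(J-1)r}\cdots M_{n+r}M_n=I+J\begin{pmatrix}\tau&-\omega\\\omega&-\tau\end{pmatrix}+O(\sqrt\lambda).
\end{equation}
Consequently,
$$
(\xi^2-\eta^2)(n+Jr)-(\xi^2-\eta^2)(n)=2J\tau|\zeta(n)|^2-4J\omega\,\xi(n)\eta(n)+O(\sqrt\lambda)|\zeta(n)|^2.
$$
Summing over a period and using $\langle\xi\eta\rangle=0$, we find $J\tau=O(\sqrt\lambda)$, and hence $J\omega\asymp\lambda^{1/4}$. So the product \eqref{block} turns every line through the angle $J\omega+O(\sqrt\lambda)$. Averaging over $n$ gives $\Gamma=\omega(1+O(\lambda^{1/4}))$, and \eqref{goal} follows again.
\end{proof}

For $1/2\le K\le q/2$, consider the comb
$$
\Pi_K=\{w=x+iy:0<x<\pi,\ y>0\}\setminus\bigcup_{0<|j|\le K}\big(t_j+i(0,h_{[j]}]\big).
$$
Let $Z_K:\Pi_K\to\Hp$ be a conformal map with $Z_K(w)=-e^{-iw}+O(1)$ as $y\to\infty$. It is unique up to a real additive constant. On the base $(0,\pi)$, put
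$$
f_K=Z_K'=\partial_y\im Z_K\ge0,\qquad\B_K=\int_0^\pi f_K(x)\,dx.
$$
The function $f_K$ extends continuously by zero to $0$, $\pi$, and the feet of the slits. For $K=1/2$ there are no slits, $Z_K=-2\cos w$, and $\B_{1/2}=4$. It is classical that $\Theta_\lambda$ maps $\Hp$ conformally onto the full comb $\Pi_{q/2}$, with the spectrum corresponding to the base \cite{MO,EY}. Hence $\B_{q/2}=|\sigma_k|$.

\begin{lemma}\label{lemvar}
We have $\Var f_K\lesssim K\B_K$.
\end{lemma}

\begin{proof}
The feet of the slits and the points $0,\pi$ are more than $2\delta$ apart, for some $\delta\asymp1/K$. At points of the base at distance at least $\delta/8$ from all of them, Schwarz reflection and the Koebe distortion theorem give $|f_K'|\lesssim Kf_K$.

It remains to treat an interval $I=[t,t+\delta/8]$ next to a slit of height $h$, where $h=\infty$ for a side wall. Intervals to the left of a slit are treated in the same way. Write $Z_K=G\circ\psi$ near $t$, as follows.

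If $h\le\delta/4$, take $\psi(w)=\sqrt{(w-t)^2+h^2}$. By reflection, $G$ is univalent in the disc about $0$ of radius $R=0.9\,\delta$. If $h>\delta/4$, take $\psi(w)=(w-t)^2$ on the quarter disc of radius $\delta/4$ to the right of $t$. Then $G$ is univalent in the disc of radius $R=\delta^2/16$.

In both cases $\psi(I)\subset[0,R/2]$, so Koebe's theorem gives $G'\asymp G'(0)$ and $|G''|\lesssim G'(0)/R$ on $\psi(I)$. Moreover, $\psi'$ is increasing on $I$ and comparable to $R/\delta$ on the right half of $I$. Thus the variation of $f_K=G'(\psi)\psi'$ on $I$ is $\lesssim G'(0)R/\delta\lesssim K\int_If_K$. Summing over all pieces proves the lemma.
\end{proof}

\begin{lemma}\label{lemadd}
If $1/2\le K<K'\le\min\{q/2,K\lambda^{-1/2}\}$, then
$$
\B_K-\B_{K'}=\big(1+O(\sqrt\lambda)\big)\sum_{K<|j|\le K'}2h_{[j]}f_K(t_j).
$$
\end{lemma}

\begin{proof}
For a suitable $\delta\asymp1/K'$, the discs $\mathbb D_j=\{|w-t_j|<\delta\}$ with $K<|j|\le K'$ are disjoint, and they avoid the walls and the slits of $\Pi_K$. By Proposition~\ref{propsmall}, $h_{[j]}/\delta=O(\sqrt\lambda)$. The map $Z_K$ extends univalently to $\mathbb D_j$ by reflection. Koebe's theorem then gives
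$$
\im Z_K=(1+O(\sqrt\lambda))f_K(t_j)\,y\qquad\text{on the $j$-th slit}.
$$
The function $U=\im(Z_K-Z_{K'})$ is bounded and harmonic in $\Pi_{K'}$. It equals $\im Z_K$ on the new slits and vanishes on the rest of the boundary. Hence $U\ge0$, and
$$
\B_K-\B_{K'}=\int_0^\pi\partial_yU(x,0)\,dx.
$$

We compare $U$ with the functions
$$
g_j(w)=\im\Big(w-t_j-\sqrt{(w-t_j)^2+h_{[j]}^2}\Big)=\im\frac{-h_{[j]}^2}{w-t_j+\sqrt{(w-t_j)^2+h_{[j]}^2}},
$$
where the root takes values in $\Hp$. Each $g_j$ is bounded and harmonic off the $j$-th slit, equals $y$ on that slit, and vanishes on $\R$. The second expression shows that $0\le g_j\le2h_{[j]}^2y/|w-t_j|^2$. By the maximum principle,
\begin{align*}
U&\le(1+C\sqrt\lambda)\sum_jf_K(t_j)g_j&&\text{in }\Pi_{K'},\\
U&\ge(1-C\sqrt\lambda)f_K(t_j)\big(g_j-2h_{[j]}^2\,y/\delta^2\big)&&\text{in }\Pi_{K'}\cap\mathbb D_j.
\end{align*}
All these functions vanish on the base, so their normal derivatives obey the same inequalities. Finally,
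$$
\partial_yg_j(x,0)=1-\frac{|x-t_j|}{\sqrt{(x-t_j)^2+h_{[j]}^2}}
$$
has integral $2h_{[j]}$ over $\R$, and integral $2h_{[j]}(1+O(h_{[j]}/\delta))$ over $\R\cap\mathbb D_j$. Integrating the two inequalities gives the claim.
\end{proof}

\begin{prop}\label{propband}
Uniformly in $k$,
$$
\log|\sigma_k|=-\Big(\frac{2\lambda}{\pi^2}+O\Big(\frac{\lambda}{\log(1/\lambda)}\Big)\Big)\log F_k+O(1).
$$
\end{prop}

\begin{proof}
Let $K,K'$ be as in Lemma~\ref{lemadd}. For an integer $n$ with $K\le n\le q/2$, split $\{1,\dots,n\}$ into blocks of a Fibonacci length $F\asymp\sqrt{nK}$ and one shorter block. Apply \eqref{dk} and Lemma~\ref{lemvar} to each full block. Since $f_K\ge0$, the sum over the shorter block is bounded by a sum over a full one. We get
$$
\sum_{j=1}^nf_K(t_{\pm j})=\frac{\B_K}{\pi}\big(n+O(\sqrt{nK})\big).
$$
The terms with $j\le K$ vanish, so summation by parts yields
$$
\sum_{K<|j|\le K'}\frac{f_K(t_j)}{|j|}=\frac{2\B_K}{\pi}\Big(\log\frac{K'}K+O(1)\Big),\qquad
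\frac1q\sum_{K<|j|\le K'}f_K(t_j)=O(\B_K).
$$
By Proposition~\ref{propsmall},
$$
2h_{[j]}=\lambda\big(1+O(\lambda^{1/4})\big)\Big(\frac1{\pi|j|}+O\Big(\frac1q\Big)\Big).
$$
Insert this in Lemma~\ref{lemadd}. Since $\log(K'/K)\le\frac12\log(1/\lambda)$, we obtain
$$
\log\frac{\B_{K'}}{\B_K}=-\frac{2\lambda}{\pi^2}\log\frac{K'}K+O(\lambda).
$$
One can pass from $K=1/2$ to $K=q/2$ in at most $1+2\log q/\log(1/\lambda)$ such steps. Adding the estimates proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmasym}{\rm (a)}]
By Proposition~\ref{propband}, there are numbers $\beta_\pm=2\lambda/\pi^2+O(\lambda/\log(1/\lambda))$ with
$$
F_k^{-\beta_+}\lesssim|\sigma_k|\lesssim F_k^{-\beta_-}.
$$
By H\"older's inequality, the bands $I$ of $\sigma_k$ satisfy $\sum|I|^s\le F_k^{1-s}|\sigma_k|^s$ for $0<s<1$. This tends to zero if $s>1/(1+\beta_-)$. In view of \eqref{cover}, $D(\lambda)\le1/(1+\beta_-)$.

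For the lower bound, recall that for large $k$ the Fibonacci potential agrees with a translate of $\lambda v$ on $2F_k$ consecutive sites \cite{su}. For $E\in\sigma_k$, take a solution $u$ for this periodic potential such that $|u|$ is $F_k$-periodic. Multiply it by a cutoff $\chi$ that is supported on these sites, equals one on a full period, and has increments $O(1/F_k)$. Then $\|(H-E)\chi u\|\lesssim F_k^{-1}\|\chi u\|$. Thus the $O(1/F_k)$-neighborhood of $\Sigma_\lambda$ contains $\sigma_k$, and so it has measure $\gtrsim F_k^{-\beta_+}$. The box counting dimension $D(\lambda)$ is therefore at least $1-\beta_+$.
\end{proof}

\section{The Dimension of the Spectrum at Large Coupling}\label{largesec}

Here we sharpen the band estimates of \cite{DEGT}. We have $\sigma_k=\{E:|x_k(E)|\le2\}$, where $x_{-1}=2$, $x_0=E$, $x_1=E-\lambda$, and
\begin{equation}\label{trace}
x_{k+1}=x_kx_{k-1}-x_{k-2},\qquad x_{k+1}^2+x_k^2+x_{k-1}^2-x_{k+1}x_kx_{k-1}=4+\lambda^2.
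\end{equation}
The following facts are due to Raymond \cite{r} and to Killip, Kiselev, and Last \cite{kkl}; see also \cite[Lemmas~1, 2, and 6]{DEGT}.

\begin{lemma}\label{lembands}
Let $\lambda\ge8$ and $k\ge3$. Each band of $\sigma_k$ meets $\Sigma_\lambda$, and it lies either in $\sigma_{k-1}$ {\rm (}type A{\rm )} or in $\sigma_{k-2}$ {\rm (}type B{\rm )}. No three consecutive sets $\sigma_k$ have a common point.
\\[1mm]
{\rm (a)} A type A band contains no band of $\sigma_{k+1}$ and exactly one band of $\sigma_{k+2}$, which has type B.
\\[1mm]
{\rm (b)} A type B band contains exactly one band of $\sigma_{k+1}$, of type A, and exactly two type B bands of $\sigma_{k+2}$. On a type B band of $\sigma_k$ we have $|x_{k-2}'|\le|x_k'|$.
\end{lemma}

Thus a type B band $I\subset\sigma_k$ has three disjoint type B \emph{children}, two in $\sigma_{k+2}$ and one in $\sigma_{k+3}$. By \eqref{cover}, they cover $I\cap\Sigma_\lambda$. Likewise, $\Sigma_\lambda$ is covered by finitely many type B bands of levels at least three.

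\begin{lemma}\label{lemratio}
As $\lambda\to\infty$, uniformly in $k$, $I$, and $E$, we have $|x_{k+2}'/x_k'|=2\lambda+O(1)$ on the first two children and $|x_{k+3}'/x_k'|=\lambda^2+O(\lambda)$ on the third.
\end{lemma}

\begin{proof}
Suppose two of three consecutive traces are bounded by $2$ in modulus. By the invariant in \eqref{trace}, the third has modulus $\lambda+O(1)$. Differentiating the invariant shows that its derivative is bounded by a constant times the larger of the other two derivatives.

On $I$ this gives $|x_{k-1}|=\lambda+O(1)$ and $x_{k-1}'=O(|x_k'|)$. Now
$$
x_{k+2}=(x_k^2-1)x_{k-1}-x_kx_{k-2}.
$$
On the first two children, this forces $|x_k|=1+O(1/\lambda)$, and differentiation gives $x_{k+2}'=(2x_kx_{k-1}+O(1))x_k'$.

On the third child, $x_k$ and $x_{k+1}$ are bounded by $2$. Differentiating the recursion, we get $x_{k+1}'=(x_{k-1}+O(1))x_k'$. We also have $|x_{k+2}|=\lambda+O(1)$ and $x_{k+2}'=O(|x_{k+1}'|)$. Therefore $x_{k+3}'=(x_{k+2}+O(1))x_{k+1}'$, and the claim follows.
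\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmasym}{\rm (b)}]
Let $I$ descend from one of the finitely many initial bands by $i$ steps of length two and $j$ steps of length three. For $t>1$, put $w_t(I)=(2t)^{-i}t^{-2j}$. Each trace maps each of its bands monotonically onto $[-2,2]$. By Lemma~\ref{lemratio}, there is therefore an absolute constant $C$ such that
$$
w_{\lambda+C}(I)\lesssim|I|\lesssim w_{\lambda-C}(I),
$$
with implied constants depending only on $\lambda$. Equation \eqref{sdef} for $s=s(t)$ is equivalent to $2(2t)^{-s}+t^{-2s}=1$. Hence $\sum w_t(I)^{s(t)}$ does not change when a band is replaced by its children.

Taking $t=\lambda-C$, we see that $\sum|I|^{s(t)}$ stays bounded over the generations. Thus $D(\lambda)\le s(\lambda-C)$.

Now take $t=\lambda+C$, and subdivide each band until $w_t(I)\le\e$ holds for the first time. Starting from one initial band, this produces at least $\e^{-s(t)}$ disjoint bands. Each has length $\gtrsim\e$ and meets $\Sigma_\lambda$. So the box counting dimension is at least $s(\lambda+C)$.
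\end{proof}

\appendix

\section{The Hyperbolicity of the Trace Map and Strict Monotonicity}

\subsection{Known Properties of the Trace Map}

The map $T(x,y,z)=(xy-z,x,y)$ preserves the surface $x^2+y^2+z^2-xyz=4+\lambda^2$, which contains the line $l_\lambda=\{(E-\lambda,E,2):E\in\R\}$. Let $\Omega_\lambda$ be the set of points of this surface with bounded full orbit. The following statements hold for every $\lambda>0$.
\\[2mm]
\textbf{I. Hyperbolicity.} The set $\Omega_\lambda$ is a transitive, locally maximal, hyperbolic Cantor set \cite{Cas,DG09,Can}. The line $l_\lambda$ meets $W^s(\Omega_\lambda)$ exactly at the energies $E\in\Sigma_\lambda$ \cite{su}, and it does so transversally \cite[Theorem~1.5]{DGY}.
\\[2mm]
\textbf{II. Continuation.} Structural stability identifies all the sets $\Omega_\lambda$ with one transitive subshift of finite type. On this subshift, $\Phi_\lambda=\log\|DT|_{E^u}\|$ is locally a real analytic function of $\lambda$ with values in a space of H\"older functions \cite{Mane,Pol}. For an invariant probability measure $\mu$, we write
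$$
\chi_\mu(\lambda)=\int\Phi_\lambda\,d\mu.
$$
By transversality, the points of $l_\lambda\cap W^s(\Omega_\lambda)$ continue along with their stable manifolds. This gives increasing homeomorphisms between the sets $\Sigma_\lambda$ that depend continuously on $\lambda$.
\\[2mm]
\textbf{III. Dimensions.} The stable holonomy is $C^1$, so dimensions along $l_\lambda$ agree with those along unstable manifolds. Thus $D(\lambda)$ is the unique zero of the pressure $s\mapsto\mathcal P(-s\Phi_\lambda)$ \cite{MM}. If $\mu$ is ergodic with entropy $h_\mu$, the set of $E\in\Sigma_\lambda$ whose forward orbit is equidistributed with respect to $\mu$ has Hausdorff dimension $h_\mu/\chi_\mu(\lambda)$ \cite{Man}.
\\[2mm]
\textbf{IV. Spectral Exponents.} Let $\mu_0$ be the measure of maximal entropy. By \cite[Theorem~1.6]{DGY} and the density of periodic measures,
$$
\dim_H\nu_\lambda=\frac{\log\phi}{\chi_{\mu_0}(\lambda)},\qquad
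\gamma_\lambda=\frac{\log\phi}{\max_\mu\chi_\mu(\lambda)},\qquad
\alpha_u^\pm(\lambda)=\frac{\log\phi}{\min_\mu\chi_\mu(\lambda)}.
$$
Moreover, $\alpha_u^\pm(\lambda)\to0$ as $\lambda\to\infty$ \cite[Theorem~1.10]{DGY}.

\subsection{Monotonicity of the Unstable Exponents}

\begin{lemma}\label{lemchi}
For every invariant probability measure $\mu$, the function $\chi_\mu$ is strictly increasing. If $\mu$ is the equilibrium state of a H\"older function, then $\chi_\mu'(\lambda)>0$ for every $\lambda>0$.
\end{lemma}

\begin{proof}
The function $N_\lambda(E)$ is jointly continuous. At gap edges its values lie in the countable set $\Z+\phi^{-1}\Z$, by gap labeling \cite{BBG}. It is therefore constant along the continuation of each gap edge and, by density, along the continuation of each point of the spectrum. Up to a countable set, the set of equidistributed energies in III thus has the form $\Sigma_\lambda\cap N_\lambda^{-1}(Y)$, with a Borel set $Y$ independent of $\lambda$.

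Theorem~\ref{thmall} now shows that $\chi_\mu$ is non-decreasing when $\mu$ is ergodic and $h_\mu>0$. Such measures are weakly dense, as one sees by Markov approximation, so the same holds for every invariant $\mu$. By II and IV, $\chi_\mu$ is analytic and unbounded. Hence it is strictly increasing.

Fix $\lambda$ and put $\Psi=\partial_\lambda\Phi_\lambda$. We have just seen that $\int\Psi\,d\mu\ge0$ for all invariant $\mu$. The inequality is strict for the six-periodic orbit of $(0,0,a)$, where $a^2=4+\lambda^2$. Indeed, on the tangent plane at this point,
$$
DT^6=\begin{pmatrix}a^2-1&-a\\a&-1\end{pmatrix}\begin{pmatrix}a^2-1&a\\-a&-1\end{pmatrix},
$$
which has determinant one and trace $a^4+2$.

Let $\mu$ be the equilibrium state of a H\"older function $\Phi$. The function $t\mapsto\mathcal P(\Phi+t\Psi)$ is convex and analytic, and its derivative at zero is $\int\Psi\,d\mu$ \cite{PP}. By the variational principle, it is non-decreasing and tends to infinity as $t\to\infty$. If its derivative at zero vanished, it would be constant for $t\le0$, and hence for all $t$ by analyticity. Therefore $\chi_\mu'(\lambda)=\int\Psi\,d\mu>0$.
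\end{proof}

\subsection{Consequences for the Spectrum}

\begin{proof}[Proof of Theorems~\ref{thmmono} and \ref{thmother}]
Apply the implicit function theorem to the equation $\mathcal P(-D(\lambda)\Phi_\lambda)=0$. It shows that $D$ is analytic and that
$$
D'(\lambda)=-D(\lambda)\,\frac{\chi_\mu'(\lambda)}{\chi_\mu(\lambda)},
$$
where $\mu$ is the equilibrium state of $-D(\lambda)\Phi_\lambda$, held fixed in the differentiation. This is negative by Lemma~\ref{lemchi}. The range of $D$ is $(0,1)$ by Theorem~\ref{thmasym}.

Since $\mu_0$ is the equilibrium state of the zero function, Lemma~\ref{lemchi} and IV give $\frac{d}{d\lambda}\dim_H\nu_\lambda<0$. Finally, the maximum and the minimum in IV are attained, and each $\chi_\mu$ is strictly increasing. Both extrema are therefore strictly increasing, which proves the claims about $\gamma_\lambda$ and $\alpha_u^\pm$.
\end{proof}

\end{document}
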